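\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\title{Small-time global exact controllability of the Korteweg--de Vries--Burgers equation with boundary controllers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Korteweg--de Vries--Burgers equation on a bounded interval can be steered from any $L^2$ state to any other, in any positive time, by boundary inputs alone. No condition is imposed on the size of the states, on the length of the interval, or on the (positive) coefficients of viscosity and dispersion. Without dispersion the statement is known to be false, even for the zero target. The usual remedy is an additional interior control. We replace it by the mean stress of a short wave, whose loss of amplitude across the domain does not depend on its frequency. The resulting force has a fixed profile and only one sign. We show that it can nevertheless create a fast leftward stream and stop a fast rightward stream, and we join the two streams by an undular bore. We also obtain small-time global exact controllability on the circle with a force supported in an arbitrary open set.
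\end{abstract}

\section{Introduction}
This paper concerns the boundary controllability of the Korteweg--de Vries--Burgers (KdVB) equation on an interval $\Omega=(0,L)$. The control system is
\begin{equation}\label{plant}
\begin{cases}
u_t+uu_x+\delta u_{xxx}-\nu u_{xx}=0 \quad\text{in }\Omega\times(0,T),\\
u(0,t)=h_1(t),\quad u(L,t)=h_2(t),\quad u_x(L,t)=h_3(t),\\
u(x,0)=u_0(x),
\end{cases}
\end{equation}
where $\delta>0$ measures the dispersion and $\nu>0$ the viscosity.

The equation describes long waves that are subject to both effects, undular bores being the standard example \cite{BS}. We wish to reach a prescribed state at a prescribed time by means of $h_1,h_2,h_3$. For small states this is essentially a linear question. For large states and short times the convection term is decisive, and the answer can be negative. Indeed, when $\delta=0$ and both Dirichlet data are controlled, Guerrero and Imanuvilov \cite{GI} proved that global null controllability fails in small time, and that global exact controllability fails even in large time.

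Two ways around this difficulty have been developed for the Burgers equation ($\delta=0$) and the KdV equation ($\nu=0$). One is to allow a long control time \cite{Cor07,Ro04,LRZ}. The other is to add an interior control which is constant in space and may take either sign. With it, Chapouly proved small-time global results for both equations \cite{ChB,ChK}. The interior control creates a fast stream, the stream carries the initial state out of the domain, and the control then stops the stream. No such input is available in \eqref{plant}, which leaves the following question.

\begin{prob}\label{prob}
Let $T>0$ and $u_0,u_1\in L^2(\Omega)$ be arbitrary. Are there boundary inputs for which the solution of \eqref{plant} satisfies $u(T)=u_1$?
\end{prob}

We answer Problem \ref{prob} affirmatively for all $\delta,\nu,L>0$. Thus both obstructions of \cite{GI} disappear in the presence of dispersion, however weak.

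The substitution $u(x,t)=\delta\tilde u(x,\delta t)$ replaces $(\delta,\nu)$ by $(1,\nu/\delta)$. We therefore take $\delta=1$ in all proofs and write
\[
P=\partial_x^3-\nu\partial_x^2,\qquad \N(u)=u_t+Pu+uu_x .
\]
A wave of large wave number $k$ is damped at the rate $\nu k^2$, but it also travels at the speed $3k^2$. Its attenuation per unit length is therefore independent of $k$. This is expressed by the identity
\begin{equation}\label{gauge}
P\big(e^{\nu x/3}y\big)=e^{\nu x/3}\Big(y_{xxx}-\frac{\nu^2}{3}y_x-\frac{2\nu^3}{27}y\Big).
\end{equation}
Through the quadratic term, such a wave exerts a mean force on the rest of the solution. We will show that \eqref{plant} can imitate in this way the auxiliary system
\begin{equation}\label{forced}
\N(v)=-\beta(t)F(x),\qquad \beta\ge0,\qquad F(x):=\frac{2\nu}{3}e^{2\nu x/3}.
\end{equation}

The force in \eqref{forced} has two drawbacks. First, it is not uniform. An impulse produces a velocity proportional to $-F$, whose characteristics cross after a distance $3/(2\nu)$, and this may be far smaller than $L$. We avoid the crossing by means of a self-similar amplitude $\beta$ and a matched compression wave. Secondly, the force has a fixed sign, so it cannot stop the stream that it has created. It can stop the opposite stream. We therefore follow the route
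\[
u_0\ \longrightarrow\ -\Lambda\ \longrightarrow\ 3\Lambda\ \longrightarrow\ u_1,\qquad \Lambda\gg1,
\]
in which the two constant states are joined by a travelling bore. This gives approximate controllability, and a local argument makes it exact.

\subsection{Further remarks on the literature}
The controllability results for KdVB with boundary or localized inputs that are known to us are local or linear. Local exact controllability on the circle was studied in \cite{ZH}. Cerpa, Montoya and Zhang \cite{CMZ} proved local controllability to trajectories on an interval with an interior control, and \cite{Ga} treats the linear equation on unbounded domains. Boundary stabilization is considered in \cite{BK}. For KdV, the local theory goes back to \cite{Ro97,Zh}, and the global and small-time questions are posed in \cite[Section 5]{CRZ}. For Burgers-type equations, Chapouly's result was extended in \cite{Ma,Rob}, still with the interior control. Small-time global controllability with a localized force was recently obtained for nonlinear Schr\"odinger equations \cite{NLS}. The passage from null to exact controllability there uses time reversibility, which KdVB lacks.

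Several of our tools are classical. Passing through a large reference flow is Coron's return method \cite{Cor}. Generating new forces from fast oscillations and a quadratic nonlinearity is the idea of Agrachev and Sarychev \cite{AS}, and the force due to an attenuated wave is familiar in physics as streaming \cite{Li}. Viscous shock profiles were used by Glass and Guerrero \cite{GG} to drive the Burgers equation to nonzero constants. The travelling waves of KdVB were analysed in \cite{BS}; we need bounds for large amplitudes and prove them below. Exponential weights for KdV are due to Kato \cite{Ka}. Our local step combines a Carleman-type estimate with the iteration behind Russell's principle \cite{Ru}.

\subsection{Notation and main result}
All states are real valued, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. We put
\[
X_T=C([0,T];L^2(\Omega))\cap L^2(0,T;H^1(\Omega))
\]
and abbreviate $L^p(0,T;E(\Omega))$ to $L^pE$. The constants $C$, and those implied by $\lesssim$, never depend on the large parameters $a$, $k$ and $\Lambda$ used below. Since $X_T\subset L^2L^\infty$, we have
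\begin{equation}\label{bilinear}
\|(uv)_x\|_{L^2H^{-1}}\lesssim\|u\|_{L^2L^\infty}\|v\|_{L^\infty L^2}\lesssim\|u\|_{X_T}\|v\|_{X_T}.
\end{equation}

A \emph{trajectory} is a function $u\in X_T$ with $\N(u)=0$ in the sense of distributions. A \emph{forced trajectory} is a function $v\in X_T$ that satisfies \eqref{forced} for some nonnegative $\beta\in L^\infty(0,T)$. Both classes are stable under concatenation in time.

If $u$ is a trajectory and $\rho\in C_c^\infty(0,T)$, the equation shows that $\int u\rho\,dt\in H^2(\Omega)$. The three traces in \eqref{plant} are thus defined as distributions in $t$. A \emph{solution} of \eqref{plant} is a trajectory with the given initial state and traces.

\begin{thm}\label{main}
Let $\delta,\nu,L,T>0$ and $u_0,u_1\in L^2(\Omega)$. There exist $h_1,h_2\in H^{1/3}(0,T)$ and $h_3\in L^2(0,T)$ such that \eqref{plant} has a unique solution $u\in X_T$, and this solution satisfies $u(T)=u_1$.
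\end{thm}

A drift term $cu_x$ may be added to the equation, since it is removed by passing to $u+c$. The periodic version is Theorem \ref{circle}.

\section{Linearized model}
\subsection{Wellposedness}
Corrections to a reference function $b$ will be obtained from the problem
\begin{equation}\label{H}
\begin{cases}
z_t+Pz+(bz)_x+\sigma zz_x=f,\\
z(0,t)=z(L,t)=z_x(L,t)=0,\qquad z(\cdot,0)=z_0,
\end{cases}
\end{equation}
where $\sigma\in\{0,1\}$, $b\in L^2L^\infty$, $f\in L^2H^{-1}$ and $z_0\in L^2(\Omega)$. In this subsection only, $\nu$ may be any real number.

Suppose first that $b=0$ and $\sigma=0$. Multiplication by $e^{\nu x/3}$ preserves the boundary conditions. Under these conditions the operator $-\partial_x^3+\frac{\nu^2}{3}\partial_x$ and its adjoint are dissipative, as in \cite[Section 3]{Ro97}. By \eqref{gauge}, $-P$ generates a strongly continuous semigroup on $L^2(\Omega)$. For regular data, multiply the equation by $2e^{ax}z$, integrate, and discard the term $z_x(0,t)^2$ on the left. This gives, for every $a\in\R$,
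\begin{equation}\label{W}
\frac{d}{dt}\int_\Omega e^{ax}z^2+(3a+2\nu)\int_\Omega e^{ax}z_x^2\le(a^3+\nu a^2)\int_\Omega e^{ax}z^2+2\langle f,e^{ax}z\rangle .
\end{equation}
Taking $3a+2\nu>0$, we see that the solution map extends to a bounded linear operator
\[
\mathcal S:L^2(\Omega)\times L^2H^{-1}\to X_T\cap L^2H^1_0 ,
\]
whose norm stays bounded as $T\to0$. By density, \eqref{W} holds for $z=\mathcal S(z_0,f)$ in the sense of distributions in $t$. By a solution of \eqref{H} we mean a function $z\in X_T$ such that $z=\mathcal S(z_0,f-(bz)_x-\sigma zz_x)$.

\begin{lem}\label{wp}
Problem \eqref{H} has a unique solution on some interval $[0,T_0]$, and
\begin{equation}\label{E}
\frac12\frac{d}{dt}\|z\|^2+\nu\|z_x\|^2\le\int_\Omega bzz_x+\langle f,z\rangle .
\end{equation}
If $\sigma=0$ or $\nu>0$, the solution exists on $[0,T]$ and
\begin{equation}\label{apriori}
\|z\|_{X_T}\le C\big(\|z_0\|+\|f\|_{L^2H^{-1}}\big),
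\end{equation}
where $C$ depends only on $\nu,L,T$ and a bound for $\|b\|_{L^2L^\infty}$.
\end{lem}

\begin{proof}
For $z\in H^1_0(\Omega)$ we have
\begin{equation}\label{agmon}
\|z\|_{L^\infty}^2\le\|z\|\,\|z_x\|.
\end{equation}
Hence $\|z\|_{L^2(0,T_0;L^\infty)}\le T_0^{1/4}\|z\|_{X_{T_0}}$ on the range of $\mathcal S$. Also, $\|b\|_{L^2(0,T_0;L^\infty)}\to0$ as $T_0\to0$. Local existence and uniqueness now follow from \eqref{bilinear} and the contraction principle. Inequality \eqref{E} is \eqref{W} with $a=0$, because $\int z^2z_x=0$.

If $\sigma=0$, the local existence time does not depend on the data, and finitely many steps give \eqref{apriori}. If $\nu>0$, then \eqref{E} implies
\[
\frac{d}{dt}\|z\|^2+\nu\|z_x\|^2\lesssim\|b\|_{L^\infty}^2\|z\|^2+\|f\|_{H^{-1}}^2 .
\]
Gronwall's lemma gives \eqref{apriori} and global existence.
\end{proof}

The reflection $(x,t)\mapsto(L-x,T-t)$ preserves the form of the equation in \eqref{H} and changes the sign of $\nu$. Lemma \ref{wp} therefore also provides solutions of this equation with a prescribed \emph{final} state. They exist on all of $[0,T]$ when $\sigma=0$, and on a short interval when $\sigma=1$.

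\begin{lem}\label{unique}
For $\nu>0$, problem \eqref{plant} has at most one solution.
\end{lem}

\begin{proof}
The difference $z$ of two solutions $u,\tilde u$ satisfies $z_t+Pz+(bz)_x=0$ with $b=(u+\tilde u)/2$. A mollification $\zeta$ of $z$ in time takes values in $H^2\cap H^1_0$ and satisfies $\zeta_x(L,t)=0$. Thus $\langle\zeta_{xxx},\zeta\rangle=\frac12\zeta_x(0,t)^2\ge0$. Testing the mollified equation with $\zeta$ and passing to the limit, we obtain \eqref{E} with $f=0$. Gronwall's lemma gives $z=0$.
\end{proof}

\subsection{Controllability}
From now on $\nu>0$. Fix $b\in X_T$ and set $\mathcal Lz=z_t+Pz+(bz)_x$. Let $J=(-1,L+1)$ and $\ell=L+2$. Extending $b$ by zero, we have $b\in L^\infty(\R;L^2(J))\cap L^2(\R;L^\infty(J))$. We first invert $\mathcal L$ in such a way that the solution is small both before and after the source acts.

\begin{lem}\label{inverse}
For every $\eps>0$ there is a bounded linear map $g\mapsto r$ from $L^2(J\times(\frac{2T}5,\frac{3T}5))$ to $X_T$ such that
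\[
\mathcal Lr=g\ \text{ in }\Omega\times(0,T),\qquad \|r(0)\|+\|r(T)\|\le\eps\|g\|_{L^2}.
\]
Here $g$ is extended by zero to all times.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $a$ be large, let $\|\cdot\|_a$ be the norm of $L^2(J\times\R;e^{-2ax}dx\,dt)$, and put $N_a(q)=a\|q\|_a+\|q_x\|_a$. We construct a linear map $(g_1,g_2)\mapsto q$ with
\begin{equation}\label{side}
q_t+Pq+aq=g_1+\partial_xg_2\ \text{ in }J\times\R,\qquad N_a(q)\lesssim a^{-1/3}\|g_1\|_a+\|g_2\|_a .
\end{equation}

Take the Fourier transform in $t$, with dual variable $\tau$, and let $Q(\zeta)=\zeta^3-\nu\zeta^2+a+i\tau$. For large $a$ and all $\tau$, the roots $\zeta_1,\zeta_2,\zeta_3$ of $Q$ satisfy
\[
|\zeta_j|\ge \tfrac12a^{1/3}\ge1,\qquad |Q'(\zeta_j)|=|3\zeta_j^2-2\nu\zeta_j|\ge|\zeta_j|^2 .
\]
In particular they are simple. Define a right inverse of $\partial_x-\zeta_j$ by
\[
R_j\phi(x)=\int_{x_j}^xe^{\zeta_j(x-y)}\phi(y)\,dy,
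\]
where $x_j=-1$ if $\operatorname{Re}\zeta_j\le a$, and $x_j=L+1$ otherwise. By Young's inequality, its norm on $L^2(J;e^{-2ax}dx)$ is at most $\min\{\ell,|a-\operatorname{Re}\zeta_j|^{-1}\}$. Considering the cases $|\zeta_j|\ge a/2$ and $|\zeta_j|<a/2$ separately, we get
\begin{equation}\label{Rj}
\|R_j\|\lesssim\min\{1,|\zeta_j|/a\}.
\end{equation}

Put $y_j=R_j(\hat g_1+\zeta_j\hat g_2)/Q'(\zeta_j)$ and $\hat q=\sum_jy_j$. The sum $\sum_j\zeta_j^n/Q'(\zeta_j)$ equals $0,0,1,\nu$ for $n=0,1,2,3$, respectively. Consequently
\[
\hat q_x=\sum_j\zeta_jy_j,\quad \hat q_{xx}=\sum_j\zeta_j^2y_j+\hat g_2,\quad \hat q_{xxx}=\sum_j\zeta_j^3y_j+\hat g_1+\nu\hat g_2+\partial_x\hat g_2 ,
\]
and the equation in \eqref{side} follows. By \eqref{Rj} and Plancherel's theorem,
\[
\|q\|_a\lesssim a^{-4/3}\|g_1\|_a+a^{-1}\|g_2\|_a,\qquad \|q_x\|_a\lesssim a^{-1}\|g_1\|_a+\|g_2\|_a .
\]
This proves \eqref{side}.

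\emph{Step 2.} Let $\theta(t)=\frac{10\ell}{T}\operatorname{dist}(t,[\frac{2T}5,\frac{3T}5])$. Since $\theta=0$ on the support of $g$, the function $r=e^{-a\theta}q$ solves $\mathcal Lr=g$ in $J\times\R$ provided that
\begin{equation}\label{fix}
q_t+Pq+aq=g+a(1+\theta')q-(bq)_x .
\end{equation}
The inequality $\|\phi\|^2_{L^\infty(J)}\lesssim\|\phi\|_{L^2(J)}\|\phi\|_{H^1(J)}$, applied to $e^{-ax}q$, gives $\|bq\|_a\lesssim a^{-1/2}N_a(q)$. Moreover $\|a(1+\theta')q\|_a\lesssim N_a(q)$. By \eqref{side}, for large $a$ equation \eqref{fix} can be solved by contraction in the norm $N_a$. The solution is linear in $g$ and satisfies $N_a(q)\lesssim\|g\|_a$. We keep its real part.

It follows that $\|q\|_{L^2(\R;H^1(J))}\lesssim e^{a\ell}\|g\|_{L^2}$. On $I=\R\setminus(\frac T5,\frac{4T}5)$ we have $\theta\ge2\ell$, and so
\begin{equation}\label{small}
\|r\|_{L^2(I;H^1(J))}\lesssim e^{-a\ell}\|g\|_{L^2}.
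\end{equation}

\emph{Step 3.} Take $\chi\in C_c^\infty(J)$ with $\chi=1$ on $\Omega$, and $\rho\in C_c^\infty(\R)$. The function $y=\rho(t)\chi(x)r$ solves $y_t+Py=G$ on $\R^2$, where
\[
G=\rho'\chi r+\rho\big([P,\chi]r-\chi(br)_x+\chi g\big).
\]
Taking the Fourier transform in $x$, we find
\[
\hat y(\xi,t)=\int_{-\infty}^te^{(i\xi^3-\nu\xi^2)(t-s)}\hat G(\xi,s)\,ds .
\]
Since $\nu>0$, the Cauchy--Schwarz inequality shows that $y\in C(\R;L^2(\R))$ and
\[
\sup_t\|y(t)\|_{L^2(\R)}\lesssim\|G\|_{L^2(\R;H^{-1}(\R))}\lesssim\|r\|_{L^2(\operatorname{supp}\rho;H^1(J))}+\|\rho g\|_{L^2}.
\]
A cutoff with $\rho=1$ on $[0,T]$ shows that $g\mapsto r$ is bounded into $X_T$. A cutoff supported in $I$ with $\rho(0)=\rho(T)=1$ gives, by \eqref{small}, $\|r(0)\|+\|r(T)\|\lesssim e^{-a\ell}\|g\|_{L^2}$. It remains to take $a$ large.
\end{proof}

\begin{prop}\label{linear}
There is a bounded linear map
\[
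\Theta:L^2(\Omega)\times L^2(\Omega)\times L^2H^{-1}\to X_T
\]
such that $z=\Theta(z_0,z_1,f)$ satisfies $\mathcal Lz=f$, $z(0)=z_0$ and $z(T)=z_1$.
\end{prop}

\begin{proof}
Subtracting a solution of \eqref{H} with $\sigma=0$, we may assume $f=0$. Extend $z_0,z_1$ by zero to $J$. Lemma \ref{wp} on $J$ and its reflected version give solutions $z^\pm$ of $\mathcal Lz^\pm=0$ with $z^+(0)=z_0$ and $z^-(T)=z_1$.

Let $\rho$ be smooth, with $\rho=1$ for $t\le2T/5$ and $\rho=0$ for $t\ge3T/5$. Then $\tilde z=\rho z^++(1-\rho)z^-$ has the required end states. The source $g=\mathcal L\tilde z=\rho'(z^+-z^-)$ satisfies $\|g\|_{L^2}\lesssim\|z_0\|+\|z_1\|$.

Take $r$ from Lemma \ref{inverse}, so that $\mathcal L(\tilde z-r)=0$. If $\eps$ is small, the linear map that sends $(z_0,z_1)$ to the end states of $\tilde z-r$ differs from the identity by an operator of norm at most $1/2$. It is therefore invertible, and composing with its inverse gives $\Theta$.
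\end{proof}

\begin{cor}\label{local}
Let $\bar u$ be a trajectory on $[0,T]$. For every $v_0$ in some $L^2$ neighborhood of $\bar u(0)$, there is a trajectory $u$ with $u(0)=v_0$ and $u(T)=\bar u(T)$.
\end{cor}

\begin{proof}
Take $b=\bar u$. If $\|v_0-\bar u(0)\|$ is small, \eqref{bilinear} shows that $z\mapsto\Theta(v_0-\bar u(0),0,-zz_x)$ is a contraction of a small ball of $X_T$. Its fixed point gives $u=\bar u+z$.
\end{proof}

\section{Nonlinear model}
\subsection{Replacing the force by a short wave}
\begin{lem}\label{wave}
Let $v$ be a forced trajectory on $[0,T]$ and let $\eps>0$. There is a trajectory $u$ with $u(0)=v(0)$ and $\|u(T)-v(T)\|<\eps$.
\end{lem}

\begin{proof}
Given another amplitude $\tilde\beta$, solve \eqref{H} with $\sigma=1$, $b=v$, $f=(\beta-\tilde\beta)F$ and $z_0=0$. Then $\N(v+z)=-\tilde\beta F$, and $\|z\|_{X_T}\lesssim\|\beta-\tilde\beta\|_{L^2(0,T)}$ by \eqref{apriori}. Approximating $\sqrt\beta$ in $L^4(0,T)$, we may thus assume that $\beta=\alpha^2$ with $\alpha\in C_c^\infty(0,T)$.

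For $k\ge1$ put
\[
w_k=2\alpha(t)e^{\nu x/3}\cos\vartheta_k,\qquad \vartheta_k=kx+\Big(k^3+\frac{\nu^2k}{3}\Big)t .
\]
By \eqref{gauge} and the double angle formula,
\[
(\partial_t+P)w_k=2\Big(\alpha'-\frac{2\nu^3}{27}\alpha\Big)e^{\nu x/3}\cos\vartheta_k,\qquad \frac{w_k^2}{2}=\beta e^{2\nu x/3}(1+\cos2\vartheta_k).
\]
The derivative of $\beta e^{2\nu x/3}$ in $x$ is $\beta F$, and it cancels the force in \eqref{forced}. Hence
\[
f_k:=\N(v+w_k)=(\partial_t+P)w_k+\big(vw_k+\beta e^{2\nu x/3}\cos2\vartheta_k\big)_x .
\]
By the Riemann--Lebesgue lemma, $f_k\rightharpoonup0$ weakly in $L^2H^{-1}$.

Let $z_k$ solve \eqref{H} with $\sigma=1$, $b=v+w_k$, $f=-f_k$ and $z_0=0$. Then $u_k=v+w_k+z_k$ is a trajectory, $u_k(0)=v(0)$, and $u_k(T)=v(T)+z_k(T)$. We must show that $z_k(T)\to0$ along a subsequence.

The functions $w_k$ are uniformly bounded, so \eqref{apriori} bounds $z_k$ in $X_T$. The equation then bounds $\partial_tz_k$ in $L^2H^{-2}$. Since $H^1(\Omega)$ embeds compactly in $C(\overline\Omega)$, the Aubin--Lions lemma \cite{Si} gives a subsequence that converges in $L^2L^\infty$ to some $z\in L^\infty L^2$. Along it,
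\[
w_kz_k\rightharpoonup0,\qquad vz_k\to vz,\qquad z_k^2\to z^2\qquad\text{in }L^2L^2 .
\]
The bounded linear operator $\mathcal S$ is weakly continuous, and therefore $z=\mathcal S(0,-(vz+z^2/2)_x)$. This means that $z$ solves \eqref{H} with $b=v$ and zero data, so $z=0$.

Finally, $w_k$ and $f_k$ vanish on a fixed interval $[T-T_0,T]$. There \eqref{E} and Gronwall's lemma give $\|z_k(T)\|\lesssim\|z_k(t)\|$ for every $t$. Integrating over this interval, we obtain $\|z_k(T)\|\lesssim\|z_k\|_{L^2L^2}\to0$.
\end{proof}

\subsection{An inviscid flow without shocks}
We call a function of $(x,s)$ \emph{piecewise smooth} if its time interval splits into finitely many subintervals, on each of which it is smooth up to the endpoints.

\begin{lem}\label{inviscid}
There exist $S>0$, a nonnegative $B\in L^\infty(0,S)$, and a piecewise smooth function $V$ on $\R\times[0,S]$ such that
\[
V_s+VV_x=-B(s)F(x),\qquad V(x,0)=0,\qquad V(x,S)=-1\qquad\text{for }x\in\overline\Omega .
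\]
Moreover, $V$ is continuous on $\overline\Omega\times[0,S]$ and $V+1$ has compact support.
\end{lem}

\begin{proof}
\emph{Step 1.} Modify $F$ outside $\overline\Omega$ so that it is smooth, bounded below by some $F_0>0$, and constant for large $|x|$. Fix $K>0$ with $K\|F'\|_{L^\infty}<1/4$. We begin with the ansatz
\begin{equation}\label{ansatz}
B(s)=\frac{K}{(1-s)^2},\qquad V(x,s)=-\frac{U(x,\tau)}{1-s},\qquad \tau=-\log(1-s).
\end{equation}
The equation becomes $U_\tau+U-UU_x=KF$. Its characteristic system is
\begin{equation}\label{char}
\dot X=-Y,\qquad \dot Y=-Y+KF(X).
\end{equation}
This system has a smooth global flow, which we write as $(X,Y)(\tau;x,y)$.

Transport a graph $y=g(x)$ by this flow. The Jacobian $D=\frac{d}{dx}X(\tau;x,g(x))$ and the slope $p$ of the transported curve satisfy
\[
\dot D=-pD,\qquad \dot p=p^2-p+KF'(X).
\]
As long as $p$ remains bounded, the curve is the graph of a smooth solution $U$ on all of $\R$. Now $\dot p>0$ at $p=-\frac12$ and at $p=\frac32$, while $\dot p<0$ at $p=\frac12$. Slopes in $[-\frac12,\frac12]$ therefore stay there forward in time, and slopes in $[\frac12,\frac32]$ stay there backward in time.

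\emph{Step 2.} Let $U^-$ be the forward solution with $U^-(\cdot,0)=0$, and let $(X_*,Y_*)$ be its characteristic starting at $(L+1,0)$. Since $Y_*\ge KF_0(1-e^{-\tau})$, there is $\tau_1>0$ with $X_*(\tau_1)=-1$. Put $d=1+Y_*(\tau_1)>1$.

Let $U^+$ be the backward solution on $[0,\tau_1]$ with $U^+(x,\tau_1)=x+d$. Its graph also contains $(X_*,Y_*)$. Thus $g^+=U^+(\cdot,0)$ vanishes at $L+1$ and has slopes in $[\frac12,\frac32]$.

We glue $U^-$ and $U^+$ along their common characteristic. Choose a smooth function $m_\eps$ with $0\le m_\eps'\le1$, $m_\eps(y)=0$ for $y\le-\eps$, and $m_\eps(y)=y$ for $y\ge\eps$. The function $g=m_\eps\circ g^+$ equals $0$ for $x\le L+1-2\eps$ and equals $g^+$ for $x\ge L+1+2\eps$. On the transition interval between these points,
\[
0\le g\le3\eps,\qquad 0\le g'\le(g^+)'.
\]

The Jacobian for the datum $g$ is $\mathcal D(\tau,x,g(x),g'(x))$, where
\[
\mathcal D(\tau,x,y,p)=\partial_xX(\tau;x,y)+p\,\partial_yX(\tau;x,y).
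\]
Let $(x,y)=(L+1,0)$ and $0\le\tau\le\tau_1$. Then $\mathcal D>0$ for $p=0$ and for $p=(g^+)'(L+1)$, because these values give the Jacobians of $U^-$ and $U^+$. Being affine in $p$, the function $\mathcal D$ is positive for all intermediate slopes as well. By continuity and compactness, for small $\eps$ the Jacobian for $g$ is positive on the whole transition interval for $0\le\tau\le\tau_1$.

Outside that interval the characteristics are those of $U^\mp$. Hence $x\mapsto X(\tau;x,g(x))$ is a diffeomorphism of $\R$, and $g$ generates a smooth solution $U$ on $\R\times[0,\tau_1]$. At time $\tau_1$ the transition interval has been carried close to $-1$. For small $\eps$ we conclude that
\[
U(x,0)=0,\qquad U(x,\tau_1)=x+d\qquad\text{for }x\in\overline\Omega .
\]
Define $V$ and $B$ by \eqref{ansatz} for $0\le s\le S_1:=1-e^{-\tau_1}$.

\emph{Step 3.} For $s>S_1$ set $B=0$. Choose a smooth function $\phi$ on $\R$ with $0\le\phi'\le1$ which equals $x+d$ on $\overline\Omega$ and equals a constant $\phi_\infty$ for $x\ge L+1$. Note that $\phi_\infty\ge L+d>L+1$.

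Continue $V$ as the solution of $V_s+VV_x=0$ with datum $-\phi/(1-S_1)$ at $s=S_1$. On $\overline\Omega$ this datum agrees with the previous piece. The characteristics are $x-\mu\phi(x)$, where $\mu=(s-S_1)/(1-S_1)$, and they do not cross while $\mu<1$. At $\mu=(L+1)/\phi_\infty<1$ the characteristic from $L+1$ reaches $0$. At that time $V$ is a negative constant on $\overline\Omega$.

The scaling $(V,B)\mapsto(cV(x,cs),c^2B(cs))$ makes this constant equal to $-1$. Finally, replace $V$ by $-1+\chi(x)(V+1)$, where $\chi\in C_c^\infty(\R)$ equals $1$ near $\overline\Omega$.
\end{proof}

\subsection{A fast bore}
\begin{lem}\label{bore}
Let $T>0$. For all large $\Lambda$ there is a smooth solution $\Phi$ of $\N(\Phi)=0$ on $\overline\Omega\times[0,\infty)$ such that
\begin{gather}
\|\Phi(0)+\Lambda\|\le\exp\big(-\tfrac12\Lambda^{7/5}\big),\qquad \int_0^\infty\|\Phi_x(t)\|^2dt\lesssim\Lambda^2,\label{b1}\\
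\sup_{t\ge T/3}\|\Phi(t)-3\Lambda\|\to0\quad\text{as }\Lambda\to\infty.\label{b2}
\end{gather}
\end{lem}

\begin{proof}
Put $\kappa=\sqrt{2\Lambda}$, $\eps=\nu/\kappa$ and $\eta=\exp(-\Lambda^{7/5})$. We may assume $\eps\le\frac12$ and $\eta<\frac14$. For $y\ge0$, let $\varphi(y)$ solve
\[
\varphi''+\eps\varphi'+\varphi(1-\varphi)=0,\qquad \varphi(0)=1-\eta,\quad\varphi'(0)=0,
\]
and set
\[
\Phi(x,t)=3\Lambda-4\Lambda\varphi\big(\kappa(\Lambda t+L-x)\big).
\]
A direct computation gives $\N(\Phi)=4\Lambda\kappa^3\big(\varphi''+\eps\varphi'+\varphi(1-\varphi)\big)'=0$.

The potential $G(\varphi)=\frac12\varphi^2-\frac13\varphi^3$ equals $\frac16$ at $-\frac12$ and at $1$. Between these points, $\frac16\varphi^2\le G\le\frac23\varphi^2$. The energy $E=\frac12\varphi'^2+G(\varphi)$ satisfies $E'=-\eps\varphi'^2$ and $E(0)<\frac16$. Hence $\varphi$ is global, and
\[
-\tfrac12<\varphi<1,\qquad|\varphi'|<1,\qquad\int_0^\infty\varphi'^2dy\le\frac1{6\eps}.
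\]
Integrating $\Phi_x^2=16\Lambda^2\kappa^2\varphi'^2$ first in $t$, we get $\int_0^\infty\|\Phi_x\|^2dt\le16L\Lambda^2/(3\nu)$.

The positive function $\psi=1-\varphi$ satisfies
\begin{equation}\label{psi}
\psi'(y)=\int_0^ye^{-\eps(y-s)}\psi(s)(1-\psi(s))\,ds .
\end{equation}
Thus $\psi'\le\int_0^y\psi$, which implies $\psi\le\eta\cosh y$. It follows that $|\Phi(x,0)+\Lambda|\le4\Lambda\eta e^{\kappa L}$, and \eqref{b1} is proved.

As long as $\psi$ has not exceeded $\frac12$, \eqref{psi} shows that $\psi'\ge0$, and so
\[
(\psi+\psi')'=(1-\eps)\psi'+\psi(1-\psi)\ge\tfrac12(\psi+\psi'),\qquad \psi+\psi'\le2 .
\]
Therefore $\psi$ first reaches $\frac14$ and $\frac12$ at points $y_0<y_1$ with
\[
y_1\le2\log(2/\eta)\lesssim\Lambda^{7/5},\qquad y_1-y_0\le2\log8<5 .
\]
By the Cauchy--Schwarz inequality, $\int_{y_0}^{y_1}\varphi'^2\ge\frac1{80}$. For $y\ge y_1$ we deduce
\[
\frac{\eps}{80}\le\frac16-E\le\frac16-G(\varphi)=\frac{\psi^2}2-\frac{\psi^3}3,
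\]
and hence $\psi\ge\sqrt\eps/7$.

Now consider the modified energy
\[
\mathcal E=E+\frac\eps2\varphi\varphi'+\frac{\eps^2}4\varphi^2=\frac14\varphi'^2+\frac14(\varphi'+\eps\varphi)^2+G(\varphi).
\]
It satisfies $\frac16\varphi^2\le\mathcal E\le\varphi^2+\varphi'^2\le2$. For $y\ge y_1$,
\[
\mathcal E'=-\frac\eps2\big(\varphi'^2+\psi\varphi^2\big)\le-\frac{\eps^{3/2}}{14}\,\mathcal E .
\]
Consequently $|\varphi(y)|\le4\exp(-\eps^{3/2}(y-y_1)/28)$. If $t\ge T/3$ and $x\in\Omega$, then $y=\kappa(\Lambda t+L-x)$ satisfies $y-y_1\gtrsim\Lambda^{3/2}$ for large $\Lambda$. Since $\eps^{3/2}\gtrsim\Lambda^{-3/4}$, we obtain $|\Phi-3\Lambda|\le16\Lambda\exp(-c\Lambda^{3/4})$ with $c>0$ independent of $\Lambda$. This proves \eqref{b2}.
\end{proof}

\subsection{Global controllability}
We need an estimate that turns approximate solutions into forced trajectories.

\begin{lem}\label{shadow}
Let $b$ be continuous and piecewise smooth on $\overline\Omega\times[0,T_0]$. Suppose that $\N(b)=-\beta F+e$, where $\beta\in L^\infty(0,T_0)$ is nonnegative. For each $v_0\in L^2(\Omega)$ there is a forced trajectory $v$ with $v(0)=v_0$ and
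\[
\|v(T_0)-b(T_0)\|\le\big(\|v_0-b(0)\|+\|e\|_{L^1L^2}\big)\exp\int_0^{T_0}\mu(t)\,dt .
\]
Here $\mu=\min\{\|b_x\|_{L^\infty},\,C_\nu\|b_x\|^{4/3}\}$, and $C_\nu$ depends only on $\nu$.
\end{lem}

\begin{proof}
Take $v=b+z$, where $z$ solves \eqref{H} with $\sigma=1$, $f=-e$ and $z_0=v_0-b(0)$. The term $\int bzz_x=-\frac12\int b_xz^2$ in \eqref{E} is at most $\|b_x\|_{L^\infty}\|z\|^2$. By \eqref{agmon} and Young's inequality, it is also at most
\[
\|b_x\|\,\|z\|^{3/2}\|z_x\|^{1/2}\le\nu\|z_x\|^2+C_\nu\|b_x\|^{4/3}\|z\|^2 .
\]
Hence $\frac12\frac d{dt}\|z\|^2\le\mu\|z\|^2+\|e\|\,\|z\|$, and Gronwall's lemma applies.
\end{proof}

\begin{prop}\label{approx}
Let $T,\eps>0$ and $u_0,u_1\in L^2(\Omega)$. There is a trajectory $u$ with $u(0)=u_0$ and $\|u(T)-u_1\|<\eps$.
\end{prop}

\begin{proof}
We may assume $u_1\in C_c^\infty(\Omega)$. By Lemma \ref{wave}, it suffices to construct forced trajectories from $u_0$ whose states at time $T$ tend to $u_1$.

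Take $V,B,S$ from Lemma \ref{inviscid}, and put $V=-1$ and $B=0$ for $s>S$. Solve the linear transport problem
\begin{equation}\label{corr}
W_s+(VW)_x=-PV\ \text{ in }\R\times(0,\infty),\qquad W(\cdot,0)=u_1
\end{equation}
by characteristics. The solution is continuous, piecewise smooth, and compactly supported in $x$ at each time. For $s\ge S$ we have $W(x,s)=W(x+s-S,S)$. We can thus fix $S'\ge S$ such that $W(\cdot,S')=0$ on $\overline\Omega$.

Let $\Lambda$ be large and $\lambda=3\Lambda$. We divide $[0,T]$ into four stages, of lengths
\[
T_1=\frac S\Lambda,\qquad T_2=\frac T3,\qquad T_3=T-T_1-T_2-T_4\ge\frac T3,\qquad T_4=\frac{S'}\lambda .
\]
The clock is reset at the start of each stage, and $v_j$ denotes the state at the end of Stage $j$.

\emph{Stage 1: creating a leftward stream.} Take $b=\Lambda V(x,\Lambda t)$, which goes from $0$ to $-\Lambda$. We have
\[
\N(b)=-\Lambda^2B(\Lambda t)F+\Lambda(PV)(x,\Lambda t).
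\]
Both the $L^1L^2$ norm of the last term and $\int_0^{T_1}\|b_x\|_{L^\infty}dt$ are independent of $\Lambda$. Lemma \ref{shadow}, applied with the initial state $u_0$, gives $\|v_1+\Lambda\|\le C$.

\emph{Stage 2: flushing the initial state.} Take $v=-\Lambda+z$, where $z$ solves \eqref{H} with $\sigma=1$, $b=-\Lambda$, $f=0$ and $z_0=v_1+\Lambda$. Since $\int bzz_x=0$, inequality \eqref{E} bounds $\|z_x\|_{L^2L^2}$ independently of $\Lambda$. Therefore $\int_0^{T_2}\|z\|_{L^\infty}dt\le C$.

Apply \eqref{W} with the source $\Lambda z_x-zz_x$ and $a=\frac12\sqrt\Lambda$. After integration by parts,
\[
\frac d{dt}\int_\Omega e^{ax}z^2\le\Big(a^3+\nu a^2-a\Lambda+\frac23a\|z\|_{L^\infty}\Big)\int_\Omega e^{ax}z^2 .
\]
For large $\Lambda$ we have $a^3+\nu a^2-a\Lambda\le-\frac14\Lambda^{3/2}$. Hence
\begin{equation}\label{flush}
\|v_2+\Lambda\|^2\le C\exp\Big(C\sqrt\Lambda-\frac T{12}\Lambda^{3/2}\Big)\le\exp(-\Lambda^{7/5}).
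\end{equation}

\emph{Stage 3: reversing the stream.} Apply Lemma \ref{shadow} with $b=\Phi$ from Lemma \ref{bore}, $\beta=0$ and $e=0$. By H\"older's inequality and \eqref{b1},
\[
\int_0^{T_3}\|\Phi_x\|^{4/3}dt\le T^{1/3}\Big(\int_0^\infty\|\Phi_x\|^2dt\Big)^{2/3}\lesssim\Lambda^{4/3}.
\]
Together with \eqref{b1} and \eqref{flush}, this gives
\[
\|v_3-\Phi(T_3)\|\le2\exp\big(C\Lambda^{4/3}-\tfrac12\Lambda^{7/5}\big).
\]
The right side tends to zero because $\frac43<\frac75$. By \eqref{b2}, $\|v_3-\lambda\|\to0$.

\emph{Stage 4: stopping the stream at the target.} Put $s=S'-\lambda t$ and
\[
b(x,t)=-\lambda V(x,s)+W(x,s).
\]
On $\Omega$ we have $b(0)=\lambda$ and $b(T_4)=u_1$. By Lemma \ref{inviscid} and \eqref{corr},
\begin{align*}
\N(b)&=\lambda^2(V_s+VV_x)-\lambda\big(W_s+(VW)_x+PV\big)+PW+WW_x\\
&=-\lambda^2B(s)F+PW+WW_x .
\end{align*}
The force has the admissible sign. The remainder $PW+WW_x$ is $O(1/\lambda)$ in $L^1L^2$, and $\int_0^{T_4}\|b_x\|_{L^\infty}dt\le C$. Lemma \ref{shadow} yields
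\[
\|v_4-u_1\|\lesssim\|v_3-\lambda\|+\lambda^{-1}\to0 .
\]
The concatenation of the four stages is the required forced trajectory.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the reflected version of Lemma \ref{wp}, there are $T_0\in(0,T)$ and a trajectory $\bar u$ on $[0,T_0]$ with $\bar u(T_0)=u_1$. Corollary \ref{local} provides a neighborhood of $\bar u(0)$ from which $u_1$ can be reached exactly in time $T_0$. By Proposition \ref{approx}, this neighborhood can be reached from $u_0$ in time $T-T_0$. Concatenation gives a trajectory from $u_0$ to $u_1$ on $[0,T]$.

It remains to arrange that the traces have the stated regularity. Apply what we have just proved on $J=(-1,L+1)$, with $u_0,u_1$ extended by zero. By Lemma \ref{wp} and its reflected version, the resulting trajectory $u$ extends to a slightly larger time interval. Let $y=\chi u$, where the smooth cutoff $\chi(x,t)$ is compactly supported in the enlarged rectangle and equals $1$ near $\overline\Omega\times[0,T]$. Then
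\[
y_t+Py+y=G\in L^2(\R;H^{-1}(\R)).
\]
Write $\langle\xi\rangle=(1+\xi^2)^{1/2}$. By the space-time Fourier transform and the Cauchy--Schwarz inequality,
\[
\sup_x\Big(\|y(x,\cdot)\|^2_{H^{1/3}(\R)}+\|y_x(x,\cdot)\|^2_{L^2(\R)}\Big)\lesssim\|G\|^2_{L^2(\R;H^{-1}(\R))}\,\sup_\tau I(\tau),
\]
where
\[
I(\tau)=\int_\R\frac{(\langle\tau\rangle^{2/3}+\xi^2)\langle\xi\rangle^2}{(\tau-\xi^3)^2+(1+\nu\xi^2)^2}\,d\xi .
\]
If $|\tau|\le1$ or $|\tau-\xi^3|\ge|\tau|/2$, the integrand is $O(\langle\xi\rangle^{-2})$. In the remaining region $|\xi|^3$ is comparable to $|\tau|$. There the substitution $\eta=\xi^3$ bounds the contribution by a constant times
\[
\int_\R\frac{|\tau|^{2/3}\,d\eta}{(\tau-\eta)^2+|\tau|^{4/3}}=\pi .
\]
So $I$ is bounded.

The functions $h_1=u(0,\cdot)$, $h_2=u(L,\cdot)$ and $h_3=u_x(L,\cdot)$ therefore lie in the stated spaces. The restriction of $u$ to $\Omega\times[0,T]$ solves \eqref{plant} with these inputs, and it is the only solution by Lemma \ref{unique}.
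\end{proof}

\section{Controllability on the circle with a localized force}
The boundary inputs can be traded for a force acting on a small part of a periodic domain. Let $\mathbb T=\R/2\pi\mathbb Z$ and consider
\begin{equation}\label{per}
u_t+uu_x+\delta u_{xxx}-\nu u_{xx}=f\ \text{ in }\mathbb T\times(0,T),\qquad u(0)=u_0 .
\end{equation}
Solutions in $C([0,T];L^2(\mathbb T))\cap L^2(0,T;H^1(\mathbb T))$ are unique, by the argument of Lemma \ref{unique}.

\begin{thm}\label{circle}
Let $\delta,\nu,T>0$, let $\omega\subset\mathbb T$ be open and nonempty, and let $u_0,u_1\in L^2(\mathbb T)$. There is $f\in L^2(0,T;H^{-1}(\mathbb T))$, supported in $\omega\times[0,T]$, for which the solution of \eqref{per} satisfies $u(T)=u_1$. If $\int_{\mathbb T}u_0=\int_{\mathbb T}u_1$, then $f$ can be chosen so that $\int_{\mathbb T}u(t)$ is constant.
\end{thm}

\begin{proof}
We may assume that $\delta=1$ and that $[-r,r]\subset\omega$ for some $r\in(0,1)$. Apply Theorem \ref{main} on $(-r,2\pi+r)$ to the periodic extensions of $u_0,u_1$, and call the trajectory $\tilde u$. Choose $\chi\in C_c^\infty(-r,2\pi+r)$ with $\sum_n\chi(x+2\pi n)=1$, and set
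\[
u(x,t)=\sum_{n\in\mathbb Z}(\chi\tilde u)(x+2\pi n,t).
\]
This periodic function lies in the energy class and has the end states $u_0,u_1$. It equals $\tilde u$ on $(r,2\pi-r)$, so $f=\N(u)$ is supported in $[-r,r]$. Moreover,
\[
(\partial_t+P)(\chi\tilde u)=[P,\chi]\tilde u-\chi\tilde u\tilde u_x .
\]
The commutator has order two, so this identity and \eqref{bilinear} give $f\in L^2(0,T;H^{-1}(\mathbb T))$.

Suppose now that the masses agree. Then $M(t)=\int_{\mathbb T}(u(t)-u_0)$ belongs to $H^1_0(0,T)$, because $M'=\langle f,1\rangle$. Take $\zeta\in C_c^\infty(-r,r)$ with integral one. The function $u-M\zeta$ has constant mass and the same end states, and the force $\N(u-M\zeta)$ has the required regularity and support.
\end{proof}

\section{Conclusion}
We have shown that the KdVB equation is globally exactly controllable in arbitrarily short time, from the boundary of an interval or from an open subset of the circle. Dispersion lets short waves reach the whole domain, and viscosity converts their amplitude into a mean force. Combined with a bore, this force takes over the role of the interior control in earlier work.

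The construction uses $\delta\ne0$, which is necessary by \cite{GI}. It also uses $\nu\neq0$, since $F$ vanishes otherwise, so it does not apply to the KdV equation itself. The wave number in Lemma \ref{wave} is selected by compactness, and we obtain no estimate of the control cost. We leave open how this cost grows as $\delta\to0$, and whether fewer than three boundary inputs suffice.

\end{document}
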